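\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Rl}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\RCD}{RCD}

\begin{document}

\title[Uniform volume growth under nonnegative Ricci curvature.]{On the uniform volume growth of manifolds with nonnegative Ricci curvature.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complete noncollapsed manifold with nonnegative Ricci curvature, we prove that the largest volume of a ball of radius $t$ is always comparable to $t^k$ for an integer $k$, and that $k$ is the asymptotic dimension of the manifold. Away from a set of volume growth $o(t^k)$, the manifold looks locally like a product of $\Rl^k$ with a compact space. The volumes of these compact spaces give the exact asymptotics of the maximal entropy of the heat kernel. No curvature decay is required.
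\end{abstract}

\maketitle

\section*{Introduction.}

This paper determines the possible rates of uniform volume growth of a complete Riemannian manifold $(M^n,g)$ with $\Ric\geq 0$. All manifolds are connected, and we set
$$
V_+(t)=\sup_{x\in M}\vol B(x,t),\qquad V_-(t)=\inf_{x\in M}\vol B(x,t).
$$
We say that $M$ is \emph{noncollapsed} if $V_-(1)>0$.

When the center is fixed, the volume of balls can grow like a fractional power of the radius. This happens on a paraboloid, and even on hyperk\"ahler four-manifolds \cite{Ha}. In his work on gravitational instantons, V.~Minerbe \cite{Mi} found that estimates which are uniform in the center are more rigid. If $\Ric\geq0$ and the curvature decays quadratically, then
\begin{equation}\label{firstgap}
V_+(t)=o(t^n)\quad\Longrightarrow\quad V_+(t)=\OO(t^{n-1}).
\end{equation}
This is the gap between ALE and ALF spaces. He also proved that gravitational instantons with uniformly cubic growth and a suitable integral bound on the curvature are asymptotic to circle fibrations. The ends of Ricci flat four-manifolds with quadratic curvature decay have since been studied in general \cite{SZ,LZ}. Recently, B.~Kong and X.~Zhu \cite{KZ} removed the decay assumption from (\ref{firstgap}).

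We show that, on noncollapsed manifolds, there is such a gap at every integer. No growth assumption is needed: the geometry selects an integer by itself.

\begin{thm}\label{main}
Let $(M^n,g)$ be complete, noncompact and noncollapsed, with $\Ric\geq0$. There is an integer $k$, $1\leq k\leq n$, with the following properties.
\begin{enumerate}
\item There are constants $0<A\leq B$ such that
$$
\forall\, t\geq1,\quad A\,t^k\leq V_+(t)\leq B\,t^k .
$$
\item The asymptotic dimension of $M$ is $k$.
\item Some pointed Gromov-Hausdorff limit of a sequence $(M,x_i)$ has the form $\Rl^k\times Y$. In every such limit, $Y$ is compact, and $\diam Y$ is bounded independently of the limit. We call these limits the \emph{models} of $M$.
\item Given $\epsilon>0$, let $Z_\epsilon$ be the set of points $x$ such that $(M,x)$ is at pointed Gromov-Hausdorff distance greater than $\epsilon$ from the set of models. Then
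$$
\sup_{x\in M}\vol\left(Z_\epsilon\cap B(x,t)\right)=o(t^k).
$$
\end{enumerate}
\end{thm}

So $V_+$ cannot behave like $t^{5/2}$ or $t^2\log t$, nor can it oscillate between two powers. Its order of magnitude is determined by a coarse topological invariant. For Ricci flat four-manifolds, the four values of $k$ lead to the local models of ALE, ALF, ALG and ALH geometry, with no assumption on curvature, topology or holonomy (Corollary \ref{flat}). The first section shows that both the supremum over centers and the noncollapsing assumption are necessary.

The first assertion comes from a gap theorem at a single scale. It is scale invariant, its constants depend only on the dimension, and it also applies to compact manifolds.

\begin{thm}\label{gap}
There are positive constants $\epsilon(n)$ and $C(n)$ with the following property. Let $(M^n,g)$ be complete with $\Ric\geq0$, and let $0\leq k\leq n$ be an integer. Assume that for one pair of radii $0<r\leq t_0$,
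$$
V_+(t_0)<\epsilon(n)\left(\frac{t_0}{r}\right)^{k+1}V_-(r).
$$
Then
$$
\forall\, t\geq t_0,\quad V_+(t)\leq C(n)\left(\frac{t}{t_0}\right)^{k}V_+(t_0).
$$
\end{thm}

This is a Riemannian counterpart of the persistence of polynomial growth in groups \cite{BT,TT}, in a setting with no symmetry.

We also identify the constant in front of $t^k$. On a model, limits of the Riemannian measure have the form $\LL^k\otimes\nu$, where $\LL^k$ is Lebesgue measure. We write $\abs{Y}=\nu(Y)$ and denote by $\Theta$ the supremum of $\abs{Y}$ over all models. On an ALF space, $\Theta$ is the length of the circle at infinity. Let $p_t(x,y)$ be the heat kernel and let
$$
S(x,t)=-\int_M p_t(x,y)\log p_t(x,y)\,d\vol(y)
$$
be its entropy. The number $e^{S(x,t)}$ is a smoothed version of $\vol B(x,\sqrt t)$, and for it the asymptotics are exact.

\begin{thm}\label{sharp}
In the setting of Theorem \ref{main}, $0<\Theta<\infty$ and
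$$
\lim_{t\to\infty}\ \frac{\sup_{x\in M}e^{S(x,t)}}{(4\pi e t)^{k/2}}=\Theta .
$$
Moreover, if $\omega_k$ is the volume of the unit ball of $\Rl^k$,
$$
\omega_k\Theta\leq\liminf_{t\to\infty}\frac{V_+(t)}{t^k}\leq\limsup_{t\to\infty}\frac{V_+(t)}{t^k}\leq C(n)\,\Theta .
$$
\end{thm}

The closest earlier work concerns Gromov's conjecture that $\Ric\geq0$ and scalar curvature at least $1$ force $V_+(t)=\OO(t^{n-2})$. It was proved by J.~Ge \cite{Ge}, by Kong and Zhu \cite{KZ} and by G.~Antonelli \cite{An}. Other integer upper bounds follow from positive intermediate curvature \cite{An,Ko}. The sharp constant in Gromov's estimate is studied in \cite{Sh}, and the relation between volume growth and Urysohn width in \cite{Ur}. In these results, the exponent is supplied by an additional hypothesis. Here it is intrinsic, and the estimate is two-sided.

The proof compares volume with the number of directions in which large balls almost split. If a large ball almost splits off $\Rl^{k+1}$, it contains many disjoint unit balls, so that $V_+(t)\geq c\,t^{k+1}$. If no large ball does, then $V_+(t)\leq C\,t^k$. For this second step we use Antonelli's method \cite{An}, which raises the number of split directions one at a time and loses a bounded factor of volume at each step. We include a proof of the version we need. Neither estimate loses a power or a logarithm, and this is why the exponent is an integer. The upper bound on the asymptotic dimension then follows from a theorem of P.~Papasoglu \cite{Pa}. For Theorem \ref{sharp}, we use the relation between entropy and Fisher information, as in \cite{Ba,Ge,Ko}, but we apply it on collapsed limits, where only $k$ directions are left.

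The paper is organized as follows. The first section contains examples. The second one relates splitting to volume growth and proves Theorem \ref{gap}. In the third one, we describe the geometry at infinity and prove Theorems \ref{main} and \ref{sharp}. An appendix provides the entropy inequality on collapsed spaces.

\section{Examples.}

\subsection{The role of the center.}

A paraboloid of revolution in $\Rl^3$ is noncollapsed and has positive curvature. Balls with a fixed center have area of order $t^{3/2}$. Far from the vertex, there are arbitrarily large almost Euclidean disks. Thus $k=2$ and the only model is $\Rl^2$.

Next, consider the quotient of $\Rl^3$ by a screw motion of angle $\theta$, as in \cite{Mi}. It is flat and noncollapsed, and its volume growth at any fixed center is quadratic. If $\theta/2\pi$ is rational, it is finitely covered by $\Rl^2\times\Sph^1$ and $k=2$. Otherwise, its injectivity radius is unbounded \cite{Mi} and $k=3$. So growth at a fixed center does not determine $k$.

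\subsection{The role of noncollapsing.}\label{collapsed}

We use doubly warped products as in \cite{PW}. Given $0<\alpha<1/4$, endow $\Rl^4\times\Sph^1$ with the metric
$$
dr^2+f^2g_{\Sph^3}+h^2d\theta^2,\qquad f=r(1+r^2)^{-1/4},\quad h=(1+r^2)^{-\alpha}.
$$
The eigenvalues of the Ricci tensor in the directions of $r$ and $\theta$ are
\begin{align*}
-3\frac{f''}{f}-\frac{h''}{h}&=\frac{18+8\alpha+(3-8\alpha-16\alpha^2)r^2}{4(1+r^2)^2},\\
-\frac{h''}{h}-3\frac{f'h'}{fh}&=\frac{\alpha\left(8+(1-4\alpha)r^2\right)}{(1+r^2)^2}.
\end{align*}
Both are positive. The remaining one,
$$
-\frac{f''}{f}+2\,\frac{1-f'^2}{f^2}-\frac{f'h'}{fh},
$$
is nonnegative because $f''\leq0$, $0<f'\leq1$ and $h'\leq0$.

For large $t$, a ball of radius $t$ centered at distance $r\geq2t$ from $\{0\}\times\Sph^1$ has volume comparable to
$$
t\,\min(t,r^{1/2})^3\,r^{-2\alpha}.
$$
This is largest for $r=t^2$. When $r\leq2t$, the volume is $\OO(t^{5/2-2\alpha})$, which is smaller. Hence $V_+(t)\asymp t^{4-4\alpha}$. Without noncollapsing, every exponent between $3$ and $4$ therefore occurs in dimension five.

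\subsection{Gravitational instantons.}

For the Taub-NUT metric, $k=3$ and the only model is $\Rl^3\times\Sph^1$. The same is true for the Gibbons-Hawking metric with potential
$$
1+\sum_{i\geq1}\frac{1}{2\abs{x-x_i}},\qquad \abs{x_i}=2^i,
$$
which is complete, hyperk\"ahler and of infinite topological type (cf.\ \cite{AKL}). Near $x_i$, for large $i$, this metric is close to the Taub-NUT metric. So the exceptional set $Z_\epsilon$ in Theorem \ref{main} can be unbounded, even on hyperk\"ahler manifolds.

\section{Splitting and volume growth.}

In this section, all manifolds are complete, $n$-dimensional and have $\Ric\geq0$. We use the Bishop-Gromov inequality freely. Unless otherwise stated, $c$ and $C$ denote positive constants depending only on $n$.

\subsection{Splitting maps.}

For a smooth map $u=(u_1,\dots,u_j)$ with values in $\Rl^j$, we set
$$
e(u)=\sum_{a,b}\abs{\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}}.
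$$

\begin{defn}
A ball $B(x,t)$ is \emph{$(j,\delta)$-split} by a harmonic map $u:B(x,t)\to\Rl^j$ if $\fint_{B(x,t)}e(u)\leq\delta$. A point $y$ is \emph{$\eta$-good for $u$ up to scale $R$} if $u$ is defined and harmonic on $B(y,R)$ and
$$
\forall\,\rho\in(0,R],\quad \fint_{B(y,\rho)}e(u)\leq\eta .
$$
\end{defn}

We allow $j=0$. Every ball is $(0,\delta)$-split, by the map to a point.

We need three standard facts from Cheeger-Colding theory (\cite{CC1,CC2}; see also \cite{CN,BPS}). They concern a sequence $(M_i,x_i)$ of pointed manifolds.
\begin{itemize}
\item[(S1)] Let $R_i\to\infty$ and let $u_i:B(x_i,R_i)\to\Rl^j$ be harmonic, with $u_i(x_i)=0$. Assume that $\fint_{B(x_i,R)}e(u_i)\to0$ for every $R>0$. Then a subsequence of $(M_i,x_i)$ converges to a product $\Rl^j\times Y$, where $Y$ is a proper geodesic space, and $u_i$ converges locally uniformly to the first projection. Limits of the normalized Riemannian measures have the form $\LL^j\otimes\nu$.
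\item[(S2)] If $(M_i,x_i)$ converges to $\Rl^j\times Y$, then for all $R,\delta>0$, the ball $B(x_i,R)$ is $(j,\delta)$-split for large $i$.
\item[(S3)] If $(M_i,x_i)$ converges to $\Rl^j\times Y$ and $Y$ contains a line, then the limit has the form $\Rl^{j+1}\times Y'$.
\end{itemize}

\begin{lem}[Good points]\label{good}
Suppose $B(x,t)$ is $(j,\delta)$-split by $u$. The points of $B(x,t/2)$ which are not $\eta$-good for $u$ up to scale $t/2$ form a set of volume at most $C\delta\eta^{-1}\vol B(x,t)$. In particular, some point is $C\delta$-good up to scale $t/2$.
\end{lem}

\begin{proof}
Each of these points is the center of a ball contained in $B(x,t)$ on which the mean of $e(u)$ exceeds $\eta$. By Vitali's lemma, we can select disjoint balls $B_l$ among them whose fivefold dilates cover the set. Its volume is then at most
$$
5^n\sum_l\vol B_l\leq\frac{5^n}{\eta}\int_{B(x,t)}e(u).
$$
For the last assertion, choose $\eta$ so that this is less than $2^{-n}\vol B(x,t)$.
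\end{proof}

\subsection{A lower bound on the volume.}

A split ball may be very collapsed, and we have no control on its topology. Still, the image of the splitting map has large measure.

\begin{prop}[Splitting forces volume]\label{lower}
There are positive constants $\eta_0(n)$ and $c(n)$ with the following property. If $1\leq j\leq n+1$ and $M$ contains a $(j,\eta_0)$-split ball of radius at least $t$, then
$$
\forall\, r\in(0,t],\quad V_+(t)\geq c\left(\frac tr\right)^jV_-(r).
$$
\end{prop}

\begin{proof}
We rescale so that $t=16$. Lemma \ref{good} provides a ball $B(y,8)$ which is $(j,C\eta_0)$-split by some map $u$. Set $w=\vol B(y,1)$ and assume $C\eta_0\leq1$. Bochner's formula gives
$$
\tfrac12\Delta\abs{\nabla u_a}^2\geq\abs{\nabla^2u_a}^2 .
$$
By the mean value inequality for subharmonic functions, $\abs{\nabla u}\leq C$ on $B(y,4)$. So $u$ is $C$-Lipschitz on $B(y,2)$. Integrating the same formula against the square of a Lipschitz cutoff, we also get
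\begin{equation}\label{hess}
\int_{B(y,2)}\abs{\nabla^2u}^2\leq Cw .
\end{equation}

Let $J\geq0$ be the determinant of the matrix $(\langle\nabla u_a,\nabla u_b\rangle)$ and let $(c_{ab})$ be its cofactor matrix. Choose a $2$-Lipschitz function $\chi$ with values in $[0,1]$, equal to $1$ on $B(y,1)$ and supported in $K=\bar B(y,3/2)$. We consider the measure
$$
\mu=u_*(\chi J\,d\vol)
$$
on $\Rl^j$. If $\eta_0$ is small enough, then $J\geq1/2$ on at least half of $B(y,1)$. Thus $\mu(\Rl^j)\geq w/4$.

For $\psi\in C_c^\infty(\Rl^j)$, we have the identity
$$
J\,(\partial_a\psi)\circ u=\sum_bc_{ab}\langle\nabla u_b,\nabla(\psi\circ u)\rangle .
$$
Since $u$ is harmonic, an integration by parts and (\ref{hess}) yield
$$
\abs{\int\partial_a\psi\,d\mu}
=\abs{\int(\psi\circ u)\sum_b\langle\nabla(\chi c_{ab}),\nabla u_b\rangle}
\leq Cw\sup\abs\psi .
$$
So $\mu$ has a compactly supported density of bounded variation, with total variation at most $Cw$. The Sobolev inequality for such functions and H\"older's inequality give
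$$
\frac w4\leq\mu(\Rl^j)\leq Cw\,\LL^j(\supp\mu)^{1/j}.
$$
The factor $w$ cancels, and $\LL^j(u(K))\geq c$.

Take a maximal $2r$-separated subset of $K$, with $N$ points. Then $u(K)$ is covered by $N$ balls of radius $Cr$, so $N\geq cr^{-j}$. The balls of radius $r$ around these points are disjoint and lie in $B(y,18)$. Hence $N\,V_-(r)\leq C\,V_+(16)$, as required.
\end{proof}

\subsection{An upper bound on the volume.}

This paragraph follows the rank improvement strategy of \cite{An}. Near a good point, either the splitting map sees all distances, or there is one more direction to split.

\begin{lem}[Dichotomy]\label{dicho}
Given $\eta>0$, there is $\delta=\delta(n,\eta)\in(0,1/4)$ with the following property. Let $0\leq j\leq n$ and let $y$ be $\delta$-good up to scale $r/\delta$ for a map $u$ with values in $\Rl^j$. Then at least one of the following holds.
\begin{itemize}
\item[(a)] For every $z$ in $B(y,r)$, $\big\vert\abs{u(z)-u(y)}-d(y,z)\big\vert\leq r/4$.
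\item[(b)] There is a $(j+1,\eta)$-split ball $B(z,\rho)$ with $d(y,z)\leq r$ and $\delta r\leq\rho\leq r$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose there are counterexamples $(M_i,y_i,u_i)$ with $r=1$, with $j$ fixed and with $\delta_i\to0$. By (S1), we may assume that $(M_i,y_i)$ converges to $\Rl^j\times Y$ and that $u_i-u_i(y_i)$ converges to the projection. If $Y$ is a point, (a) holds for large $i$, a contradiction.

Otherwise, a nontrivial minimizing geodesic starts from the base point of $Y$. Let $w$ be an interior point of this geodesic, at distance less than $1$ from the base point, and let $z_i\in M_i$ converge to $(0,w)$. Choose $\rho_l\to0$ such that the rescalings of $\Rl^j\times Y$ by $\rho_l^{-1}$ at $(0,w)$ converge. Their limit is $\Rl^j\times Y'$, where $Y'$ contains a line.

If $i_l$ grows fast enough, $(M_{i_l},\rho_l^{-1}d,z_{i_l})$ has the same limit, and $\delta_{i_l}\leq\rho_l$. By (S3) and (S2), the ball $B(z_{i_l},\rho_l)$ is $(j+1,\eta)$-split for large $l$. So (b) holds, which is again a contradiction.
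\end{proof}

\begin{prop}[Volume forces splitting]\label{upper}
Let $\eta>0$ and $0\leq k\leq n$. If no ball of radius at least $t_0$ in $M$ is $(k+1,\eta)$-split, then
$$
\forall\,t\geq t_0,\quad V_+(t)\leq C(n,\eta)\left(\frac t{t_0}\right)^kV_+(t_0).
$$
\end{prop}

\begin{proof}
We rescale so that $t_0=1$. In this proof, constants depend on $n$ and $\eta$. We prove the following statement by decreasing induction on $j$, from $k+1$ to $0$.
\begin{itemize}
\item[$(H_j)$] There are positive constants $\eta_j$ and $C_j$ such that every $(j,\eta_j)$-split ball $B(x,t)$ has volume at most $C_j\,V_+(1)\,(1+t)^k$.
\end{itemize}
Statement $(H_{k+1})$ holds with $\eta_{k+1}=\eta$, because the balls in question have radius less than $1$. Statement $(H_0)$ implies the proposition.

Assume $(H_{j+1})$, with $j\leq k$, and let $\delta=\delta(n,\eta_{j+1})$ be given by Lemma \ref{dicho}. Let $B(x,t)$ be $(j,\eta_j)$-split by $u$, where $\eta_j$ is to be chosen. Set $T=\delta t/2$. If $T\leq1$, the estimate follows from the Bishop-Gromov inequality, so we assume $T>1$.

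Let $G$ be the set of points of $B(x,T/4)$ which are $\delta$-good for $u$ up to scale $t/2=T/\delta$. By Lemma \ref{good}, we can fix $\eta_j$ so small that
\begin{equation}\label{Glarge}
\vol G\geq\tfrac12\vol B(x,T/4)\geq c\vol B(x,t).
\end{equation}
Lemma \ref{dicho} applies at every $y\in G$ and every scale $r\leq T$. Among the numbers $T,T/2,T/4,\dots$, let $s(y)$ be the largest $r$ such that either $r\leq1$, or (a) fails at $y$ at scale $r$. Then $1/2<s(y)\leq T$. We claim that
\begin{equation}\label{stop}
\vol B(y,s(y))\leq C\,V_+(1)\,s(y)^k .
\end{equation}
This is clear if $s(y)\leq1$. If not, (b) provides a $(j+1,\eta_{j+1})$-split ball $B(z,\rho)$ with $\rho\leq s(y)$ and
$$
\vol B(y,s(y))\leq\vol B(z,2s(y))\leq(2/\delta)^n\vol B(z,\rho).
$$
Then (\ref{stop}) follows from $(H_{j+1})$.

By Vitali's lemma, there are finitely many points $y_l\in G$ such that, with $s_l=s(y_l)$, the balls $B(y_l,s_l)$ are disjoint and the balls $B(y_l,5s_l)$ cover $G$. Consider two distinct centers and set $d=d(y_l,y_m)$, so that $s_l+s_m\leq d<T/2$. Let $r$ be the smallest of the numbers $T,T/2,\dots$ exceeding $d$. Then $s_l<r\leq2d$. So (a) holds at $y_l$ at scale $r$, and
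$$
\frac{s_l+s_m}{2}\leq\frac d2\leq\abs{u(y_l)-u(y_m)}\leq\frac{3d}2\leq T .
$$
The Euclidean balls with centers $u(y_l)$ and radii $s_l/2$ are thus disjoint, and they lie in a ball of radius $2T$. Therefore
$$
\sum_ls_l^j\leq(4T)^j .
$$
When $j=0$, the previous display shows that there is only one center, so this still holds. Since $j\leq k$ and $s_l\leq T$, we deduce from (\ref{stop}) that
$$
\vol G\leq C\,V_+(1)\sum_ls_l^k\leq C\,V_+(1)\,T^{k-j}\sum_ls_l^j\leq C\,V_+(1)\,T^k .
$$
With (\ref{Glarge}), this proves $(H_j)$.
\end{proof}

\subsection{The gap theorem.}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $\epsilon(n)$ be the constant $c(n)$ of Proposition \ref{lower}. By that proposition, the hypothesis implies that no ball of radius at least $t_0$ is $(k+1,\eta_0)$-split. We conclude by Proposition \ref{upper}, with $\eta=\eta_0(n)$.
\end{proof}

\begin{cor}[Integer growth]\label{integer}
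If $M$ is noncompact and noncollapsed, there are an integer $1\leq k\leq n$ and constants $0<A\leq B$ such that $At^k\leq V_+(t)\leq Bt^k$ for every $t\geq1$.
\end{cor}

\begin{proof}
Let $k$ be the smallest nonnegative integer such that
$$
\liminf_{t\to\infty}\frac{V_+(t)}{t^{k+1}}=0 .
$$
Bishop's inequality gives $k\leq n$. Since $V_-(1)>0$, Theorem \ref{gap} applies with $r=1$ and some large $t_0$. Hence $V_+(t)\leq Bt^k$ for $t\geq1$. The volume of $M$ is infinite, so $k\geq1$. The minimality of $k$ now gives $\liminf V_+(t)/t^k>0$, whence the lower bound.
\end{proof}

\section{The geometry at infinity.}

From now on, $M$ is as in Theorem \ref{main}, and $k$, $A$, $B$ are given by Corollary \ref{integer}. By Proposition \ref{lower} and the bound $V_+(t)\leq Bt^k$, there is a number $t_0$ such that
\begin{equation}\label{nosplit}
\text{no ball of radius at least $t_0$ is $(k+1,\eta_0)$-split.}
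\end{equation}

\subsection{The models.}

\begin{prop}[Existence of models]\label{models}
Some pointed limit of a sequence $(M,x_i)$ has the form $\Rl^k\times Y$. In all such limits, $Y$ is compact, with uniformly bounded diameter. Moreover,
$$
0<\omega_k\Theta\leq\liminf_{t\to\infty}\frac{V_+(t)}{t^k}.
$$
\end{prop}

\begin{proof}
The function $V_+(t)$ is not $\OO(t^{k-1})$. So, by Proposition \ref{upper}, $M$ contains a $(k,1/i)$-split ball of radius at least $i$, for every $i$. Lemma \ref{good} gives a point $x_i$ which is $C/i$-good up to scale $i/2$. By (S1), a subsequence of $(M,x_i)$ converges to a product $\Rl^k\times Y$.

Suppose the diameters of the factors $Y$ are not bounded. Then there are models $\Rl^k\times Y_l$, not necessarily distinct, such that $Y_l$ contains a minimizing geodesic of length $l$. We base them at the midpoints of these geodesics. A subsequence converges to $\Rl^k\times Y'$, where $Y'$ contains a line. By a diagonal argument, this is again a pointed limit of $M$. Then (S3) and (S2) contradict (\ref{nosplit}).

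The volumes of unit balls of $M$ are bounded above and below. So the Riemannian measures subconverge without normalization, to a measure $\LL^k\otimes\nu$ with $\abs Y=\nu(Y)>0$. For $t>\diam Y$, a ball of radius $t$ in the model has measure at least $\omega_k\abs Y(t-\diam Y)^k$, and at most $V_+(t)$. The last assertion follows.
\end{proof}

\subsection{Asymptotic dimension.}

Recall that a metric space has asymptotic dimension at most $j$ if, for every $R$, it has a cover by sets of uniformly bounded diameter such that each ball of radius $R$ meets at most $j+1$ of them. This notion is invariant under quasi-isometries.

\begin{prop}\label{asdim}
The asymptotic dimension of $M$ is $k$.
\end{prop}

\begin{proof}
Take a maximal $1$-separated subset of $M$ and join two of its points by an edge when their distance is at most $3$. This graph is quasi-isometric to $M$. Its balls of radius $t$ have at most $V_+(3t+1)/V_-(1/2)=\OO(t^k)$ vertices. Papasoglu \cite{Pa} proved that a connected graph whose balls of radius $t$ have $o(t^{k+1})$ vertices, uniformly in the center, has asymptotic dimension at most $k$. This gives the upper bound.

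Suppose the asymptotic dimension is at most $k-1$. Cover $M$ by sets $U$ of diameter at most $D$, so that each ball of radius $3$ meets at most $k$ of them. Let $Q=[0,D+2]^k$. By Proposition \ref{models}, there is a map $\phi:Q\to M$ which changes distances by less than $1$.

The closures of the nonempty sets $\phi^{-1}(U)$ form a finite closed cover of $Q$. Each of them has diameter at most $D+1$, so none meets two opposite faces. By Lebesgue's covering theorem, some point $q$ belongs to $k+1$ of them. Then $B(\phi(q),3)$ meets $k+1$ of the sets $U$, a contradiction.
\end{proof}

\subsection{Blow-downs.}

We call \emph{blow-down} of $M$ any pointed measured Gromov-Hausdorff limit $(X,d,m,x)$, with $m\neq0$, of a sequence
$$
(M,\ R_i^{-1}d,\ R_i^{-k}\vol,\ x_i),\qquad R_i\to\infty .
$$
The base points may move. Blow-downs are $\RCD(0,n)$ spaces, and they satisfy
\begin{equation}\label{ahlfors}
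\forall\, z\in X,\ \forall\, r>0,\quad m(B(z,r))\leq Br^k .
\end{equation}
We first look at those which are Euclidean. The next lemma connects their density, which is seen at scale $R_i$, with the models, which are seen at scale $1$.

\begin{lem}[Euclidean blow-downs]\label{density}
Suppose $R_i\to\infty$ and $(M,R_i^{-1}d,R_i^{-k}\vol,x_i)$ converges to $(\Rl^k,\theta\LL^k,0)$, with $\theta>0$. Then $\theta\leq\Theta$. Moreover, there are sets $G_i\subset B(x_i,R_i)$ such that
$$
\frac{\vol G_i}{\vol B(x_i,R_i)}\to1
$$
and such that, for any choice of $y_i\in G_i$, every subsequential limit of $(M,y_i)$ is a model.
\end{lem}

\begin{proof}
By (S2) and a diagonal argument, there are numbers $L_i\to\infty$ such that $B(x_i,2L_iR_i)$ is $(k,L_i^{-n-2})$-split by a map $u_i$, with $u_i(x_i)=0$. Let $G_i$ be the set of points of $B(x_i,R_i)$ which are $L_i^{-1}$-good for $u_i$ up to scale $L_iR_i$. Lemma \ref{good} gives
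$$
\vol\left(B(x_i,R_i)\setminus G_i\right)\leq CL_i^{-n-1}\vol B(x_i,2L_iR_i)\leq CL_i^{-1}\vol B(x_i,R_i).
$$
If $y_i\in G_i$, then (S1) shows that subsequential limits of $(M,y_i)$ are models, and that $u_i-u_i(y_i)$ subconverges to the projection. This proves the second assertion.

We can also apply (S1) to $u_i/R_i$ on the rescaled manifolds. Since a projection is $1$-Lipschitz, we find
\begin{equation}\label{image}
\abs{u_i}\leq(1+o(1))R_i\quad\text{on }B(x_i,R_i).
\end{equation}

Let $\delta=\delta(n,\eta_0)$ be given by Lemma \ref{dicho} and set $s=t_0/\delta$. This number does not depend on $i$. For large $i$, the lemma applies at every point of $G_i$ and every scale $r\in[s,4R_i]$, and (\ref{nosplit}) excludes (b). Taking $r=2d(y,z)$ in (a), we obtain for $y,z\in G_i$:
$$
d(y,z)\geq s\quad\Longrightarrow\quad\abs{u_i(y)-u_i(z)}\geq\tfrac12d(y,z).
$$
So, for every $\xi\in\Rl^k$, the set $F_i(\xi)=\{y\in G_i:\abs{u_i(y)-\xi}<s\}$ has diameter at most $4s$. We claim that
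\begin{equation}\label{fiber}
\limsup_{i\to\infty}\ \sup_{\xi\in\Rl^k}\vol F_i(\xi)\leq\Theta\,\omega_ks^k .
\end{equation}
Indeed, take any $\xi_i$ with $F_i(\xi_i)\neq\emptyset$, and $y_i\in F_i(\xi_i)$. Then $F_i(\xi_i)\subset\bar B(y_i,4s)$. Along a subsequence, $(M,\vol,y_i)$ converges to a model $\Rl^k\times Y$, the maps $u_i-u_i(y_i)$ converge to the projection, and $\xi_i-u_i(y_i)$ converges to some $\xi$. All limit points of the sets $F_i(\xi_i)$ lie in the compact set $\bar B(\xi,s)\times Y$. Its measure is $\omega_ks^k\abs Y$, and (\ref{fiber}) follows.

Finally, we integrate over $\xi$. By Fubini's theorem, (\ref{image}) and (\ref{fiber}),
$$
\omega_ks^k\vol G_i=\int_{\Rl^k}\vol F_i(\xi)\,d\xi\leq(\Theta+o(1))\,\omega_ks^k\cdot\omega_kR_i^k .
$$
Since $R_i^{-k}\vol G_i\to\theta\omega_k$, we get $\theta\leq\Theta$.
\end{proof}

\begin{prop}[Structure of blow-downs]\label{blow}
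Let $(X,d,m)$ be a blow-down of $M$. For $m$-almost every $z$, there is $\theta(z)\in(0,\Theta]$ such that
\begin{equation}\label{tangent}
(X,\ r^{-1}d,\ r^{-k}m,\ z)\longrightarrow(\Rl^k,\theta(z)\LL^k,0)\quad\text{as }r\to0 .
\end{equation}
\end{prop}

\begin{proof}
By (\ref{ahlfors}), $X$ is not a point. The structure theory of $\RCD$ spaces (see (R1) in the appendix) gives (\ref{tangent}), with some integer $j$ in place of $k$ and with $0<\theta(z)<\infty$. Estimate (\ref{ahlfors}) forces $j\geq k$.

By a diagonal argument, $\Rl^j$ is a limit of spaces $(M,R_i^{-1}d,y_i)$ with $R_i\to\infty$. So (S2) and (\ref{nosplit}) force $j\leq k$. The same diagonal argument shows that $(\Rl^k,\theta(z)\LL^k,0)$ is a blow-down of $M$. Hence $\theta(z)\leq\Theta$, by Lemma \ref{density}.
\end{proof}

\begin{prop}[The exceptional set]\label{except}
For every $\epsilon>0$,
$$
\sup_{x\in M}\vol(Z_\epsilon\cap B(x,t))=o(t^k).
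$$
\end{prop}

\begin{proof}
Otherwise, there are points $x_i$ and radii $R_i\to\infty$ such that $R_i^{-k}\vol(Z_\epsilon\cap B(x_i,R_i))$ stays away from $0$. A subsequence defines a blow-down $(X,d,m)$, and the restrictions of $R_i^{-k}\vol$ to $Z_\epsilon$ converge to a nonzero measure $\zeta\leq m$.

The measure $m$ is doubling, so Lebesgue's differentiation theorem holds on $X$. We can therefore find a point $z$ where (\ref{tangent}) holds and where $\zeta(B(z,r))/m(B(z,r))$ has a positive limit as $r\to0$. A diagonal argument produces points $x_i'$ and radii $R_i'\to\infty$ as in Lemma \ref{density}, such that $Z_\epsilon$ fills a fixed positive proportion of $B(x_i',R_i')$. Then $Z_\epsilon$ meets $G_i$ for large $i$. This is impossible, since sequences based in $G_i$ subconverge to models.
\end{proof}

\subsection{The sharp constant.}

On any $\RCD(0,n)$ space $(X,d,m)$, we define the entropy $S(x,t)$ as in the introduction and set
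$$
\NN(x,t)=S(x,t)-\frac k2\log(4\pi et).
$$
On $(\Rl^k,\theta\LL^k)$, this function is the constant $\log\theta$. If $(d,m)$ is replaced by $(R^{-1}d,R^{-k}m)$, then $\NN(x,t)$ is replaced by $\NN(x,R^2t)$. By Lemma \ref{cont} in the appendix, $\NN$ is continuous under pointed measured convergence, and
\begin{equation}\label{compare}
\abs{\NN(x,t)-\log\frac{m(B(x,\sqrt t))}{t^{k/2}}}\leq C(n).
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
We must show that $\sup_M\NN(\cdot,t)$ tends to $\log\Theta$.

Consider a model $\Rl^k\times Y$, with base point $o$. By continuity, for every $t$,
$$
\sup_M\NN(\cdot,t)\geq\NN_{\Rl^k\times Y}(o,t).
$$
Since $Y$ is compact, the rescalings of the model converge to $(\Rl^k,\abs Y\LL^k)$ as $R\to\infty$. So the right-hand side tends to $\log\abs Y$ as $t\to\infty$. Taking the supremum over all models, we get
$$
\liminf_{t\to\infty}\ \sup_M\NN(\cdot,t)\geq\log\Theta .
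$$

Conversely, let $t_i\to\infty$ and $x_i\in M$ be such that $\NN(x_i,t_i)$ tends to the upper limit of $\sup_M\NN(\cdot,t)$. This limit is at least $\log\Theta$. By (\ref{compare}), the numbers $t_i^{-k/2}\vol B(x_i,\sqrt{t_i})$ stay away from $0$. So a subsequence, with $R_i=\sqrt{t_i}$, defines a blow-down $(X,d,m,x)$, and
$$
\NN(x_i,t_i)\to\NN_X(x,1).
$$
By (\ref{ahlfors}) and Proposition \ref{blow}, Proposition \ref{entropy} of the appendix applies to $X$. It gives $\NN_X(x,1)\leq\log\Theta$.

The upper bound on $V_+$ now follows from (\ref{compare}). The lower bound, and the fact that $0<\Theta<\infty$, follow from Proposition \ref{models}.
\end{proof}

\subsection{Where do we stand?}

The four assertions of Theorem \ref{main} are Corollary \ref{integer} and Propositions \ref{asdim}, \ref{models} and \ref{except}. For Ricci flat manifolds, the models can be described explicitly when $n-k$ is small.

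\begin{cor}\label{flat}
In Theorem \ref{main}, assume that $\Ric=0$ and $k\geq n-3$. Then in every model, $Y$ is a closed flat manifold of dimension $n-k$, and the convergence is smooth. In particular, for every $\epsilon>0$,
$$
\sup_{x\in M}\vol\left\{y\in B(x,t):\abs{\Rm}(y)>\epsilon\right\}=o(t^k).
$$
\end{cor}

\begin{proof}
By Cheeger and Naber \cite{CN}, a noncollapsed limit of Ricci flat $n$-manifolds is smooth outside a closed set of Hausdorff dimension at most $n-4$, and the convergence is smooth outside this set. The singular set of a model is invariant under $\Rl^k$, so it is empty. Thus $Y$ is a closed Ricci flat manifold of dimension at most $3$, hence flat. By smooth convergence, the set where $\abs\Rm>\epsilon$ is contained in $Z_{\epsilon'}$ for some $\epsilon'>0$. We conclude by Proposition \ref{except}.
\end{proof}

In dimension four, the condition on $k$ is automatic. So every complete, noncompact and noncollapsed Ricci flat four-manifold falls into exactly one of the following classes.
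\begin{center}
\begin{tabular}{c|l|l}
$V_+(t)\asymp$ & models & example\\ \hline
$t^4$ & $\Rl^4$ & ALE\\
$t^3$ & $\Rl^3\times\Sph^1$ & ALF\\
$t^2$ & $\Rl^2\times{}$(closed flat surface) & ALG\\
$t$ & $\Rl\times{}$(closed flat three-manifold) & ALH
\end{tabular}
\end{center}

These results have two limitations. First, the models describe only the part of $M$ which carries the maximal volume growth. As the examples show, they need not describe a whole end. Second, we obtain an exact constant for the entropy, but not for the volume of balls. We do not know whether $V_+(t)/t^k$ always converges to $\omega_k\Theta$.

\appendix

\section{Entropy and dimension.}

Let $(X,d,m)$ be an $\RCD(0,n)$ space which is not a point. This class contains the complete $n$-manifolds with $\Ric\geq0$ and their pointed measured limits. We denote by $P_t=e^{t\Delta}$ the heat semigroup and by $p_t$ its kernel. We use the following known results.
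\begin{itemize}
\item[(R1)] There is an integer $j$ such that, for almost every $z$, the spaces $(X,r^{-1}d,r^{-j}m,z)$ converge to $(\Rl^j,\theta(z)\LL^j,0)$ as $r\to0$, with $0<\theta(z)<\infty$ \cite{BS,AHT}. The tangent module, in which gradients take their values, has dimension $j$ \cite{GP}.
\item[(R2)] The heat kernel satisfies the Gaussian bounds \cite{JLZ}
$$
\frac{e^{-d(x,y)^2/3t}}{C\,m(B(x,\sqrt t))}\leq p_t(x,y)\leq\frac{C\,e^{-d(x,y)^2/5t}}{m(B(x,\sqrt t))},
$$
with $C=C(n)$. The same upper bound holds for $\sqrt t\,\abs{\nabla p_t}$.
\item[(R3)] Heat kernels converge locally uniformly under pointed measured Gromov-Hausdorff convergence \cite{AHT}.
\item[(R4)] For $f\in L^2\cap L^\infty$, the reverse Poincar\'e inequality
$$
2t\abs{\nabla P_tf}^2\leq P_t(f^2)-(P_tf)^2
$$
holds almost everywhere \cite{AGS}.
\end{itemize}

\begin{lem}\label{cont}
We have $\abs{S(x,t)-\log m(B(x,\sqrt t))}\leq C(n)$. For fixed $t$, the number $S(x,t)$ is continuous under pointed measured convergence of $(X,d,m,x)$.
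\end{lem}

\begin{proof}
By (R2),
$$
\abs{\log p_t(x,y)+\log m(B(x,\sqrt t))}\leq C+\frac{d(x,y)^2}{3t}.
$$
By (R2) again and the doubling property, the integral of the right-hand side against $p_t(x,y)\,dm(y)$ is at most $C(n)$. Moreover, the contribution of the region $d(x,y)\geq L\sqrt t$ tends to $0$ as $L\to\infty$, uniformly in the space. The first assertion follows, and the second follows from (R3).
\end{proof}

In the next inequality, the dimension is that of the tangent spaces, not the upper bound $n$.

\begin{prop}[Entropy comparison]\label{entropy}
Assume that $m(B(z,r))\leq Br^k$ for all $z$ and $r$. Assume also that (R1) holds with $j=k$ and with $\theta\leq\Theta$ almost everywhere. Then, for all $x$ and $T>0$,
$$
S(x,T)\leq\frac k2\log(4\pi eT)+\log\Theta .
$$
\end{prop}

\begin{proof}
We first bound the Fisher information with respect to the starting point,
$$
I(z,\tau)=\int_X\frac{\abs{\nabla_zp_\tau(z,y)}^2}{p_\tau(z,y)}\,dm(y).
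$$
Fix $\tau>0$ and a measurable orthonormal frame $e_1,\dots,e_k$ of the tangent module. Let $q_a(z,y)$ be a jointly measurable version of $\langle\nabla p_\tau(\cdot,y),e_a\rangle(z)$. If $f$ is continuous with compact support, (R2) allows us to differentiate $P_\tau f$ under the integral sign. Then (R4) gives, for almost every $z$,
$$
\left(\int q_a(z,y)f(y)\,dm(y)\right)^2\leq\frac1{2\tau}\int f(y)^2p_\tau(z,y)\,dm(y).
$$
Using a countable dense family, we see that for almost every $z$ this holds for all such $f$ at once. By duality in $L^2(p_\tau(z,\cdot)\,m)$, we get $\int q_a^2/p_\tau\,dm\leq1/(2\tau)$. Summing over $a$, we find
\begin{equation}\label{fisher}
I(z,\tau)\leq\frac k{2\tau}\quad\text{for almost every }z .
\end{equation}

Now fix $0<s<T$ and $y\in X$, and set $f_\tau=p_\tau(\cdot,y)$. Differentiating $\tau\mapsto P_{T-\tau}(f_\tau\log f_\tau)(x)$ gives the usual interpolation formula
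$$
P_{T-s}(f_s\log f_s)(x)-(f_T\log f_T)(x)=\int_s^TP_{T-\tau}\left(\frac{\abs{\nabla f_\tau}^2}{f_\tau}\right)(x)\,d\tau .
$$
It is justified by first using $(f_\tau+\epsilon)\log(f_\tau+\epsilon)$ and then letting $\epsilon$ decrease to $0$. We integrate this formula with respect to $y$, which (R2) allows. With (\ref{fisher}), we obtain
$$
S(x,T)-P_{T-s}\big(S(\cdot,s)\big)(x)=\int_s^TP_{T-\tau}\big(I(\cdot,\tau)\big)(x)\,d\tau\leq\frac k2\log\frac Ts .
$$
In terms of $\NN(z,t)=S(z,t)-\frac k2\log(4\pi et)$, this reads
\begin{equation}\label{sub}
\NN(x,T)\leq\int_Xp_{T-s}(x,z)\,\NN(z,s)\,dm(z).
\end{equation}

It remains to let $s$ go to $0$. By Lemma \ref{cont} and the bound on the measure of balls, $\NN$ is bounded from above. By (R1), scaling and Lemma \ref{cont}, $\NN(z,s)$ tends to $\log\theta(z)\leq\log\Theta$ for almost every $z$. The probability densities $p_{T-s}(x,\cdot)$ converge pointwise to $p_T(x,\cdot)$. Fatou's lemma, applied to $(\sup\NN-\NN(\cdot,s))\,p_{T-s}(x,\cdot)$, then turns (\ref{sub}) into $\NN(x,T)\leq\log\Theta$.
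\end{proof}

\end{document}
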